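\documentclass[12pt, a4paper]{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{qu}{Question}

\theoremstyle{remark}
\newtheorem*{claim}{Claim}

\numberwithin{equation}{section}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\PSL}{PSL}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Gr}{{\mathfrak G}}
\newcommand{\id}{{\rm id}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Boundedly simple groups of intermediate growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinite finitely generated amenable groups which are boundedly (uniformly) simple. They are $2$-generated, periodic and of intermediate growth. They contain every finite group, and every isomorphism between two of their finite subgroups is induced by a conjugation. It follows that the square of every nontrivial conjugacy class is the whole group, which is the best possible bound for groups of subexponential growth. The groups are also divisible, they have only two indecomposable characters, and their probability measure preserving actions without fixed points are essentially free.
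\end{abstract}

\maketitle

\section{Introduction}

In a simple group $G$ every element is a product of conjugates of $g$ and $g^{-1}$, for any given $g\neq 1$. If $N$ factors always suffice, that is, if
\[G=\left(g^G\cup (g^{-1})^G\right)^{\leq N}\quad\text{for all } g\ne 1,\]
then $G$ is called \emph{$N$-boundedly simple}. A group with this property for some $N$ is \emph{boundedly simple} (in \cite{gg}, \emph{uniformly simple}). These are exactly the groups whose ultrapowers are all simple \cite{gis}.

Gismatullin \cite{gis} determined which of Tits' simple groups of automorphisms of colored trees are boundedly simple, and Gal and Gismatullin \cite{gg} derived bounded simplicity from proximality for many other transformation groups. Their finitely generated examples, such as the Higman--Thompson groups, act by compressing large sets into small ones, and so they are not amenable. Further finitely generated examples come from small cancellation theory \cite{mur,osin}. In this paper we ask whether an infinite finitely generated boundedly simple group can be amenable.

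Simplicity alone is no obstacle. Juschenko and Monod \cite{jm} proved amenability of the finitely generated simple groups obtained by Matui \cite{matui} from minimal subshifts, and Nekrashevych \cite{nek} found simple groups of intermediate growth. See \cite{ks} for another construction, and \cite{oai} for a finitely presented simple amenable group. However, the groups of \cite{jm,nek} are not boundedly simple, and amenability is the reason. They act on a Cantor set, so they preserve a probability measure on it. The measure of the support is then subadditive and invariant under conjugation, and it takes arbitrarily small positive values.

Without finite generation there is a classical source of examples.

\begin{thm}{\cite{hall}}
Up to isomorphism there is exactly one countable locally finite group $U$ such that every finite group embeds in $U$ and any two embeddings of a finite group in $U$ are conjugate. Every countable locally finite group embeds in $U$.
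\end{thm}

We call $U$ \emph{Hall's universal group}. Let us say that a group $G$ has \emph{Hall's property} if
\begin{itemize}
\item[(H1)] every element of $G$ has finite order,
\item[(H2)] every finite group embeds in $G$,
\item[(H3)] any two embeddings of a finite group in $G$ differ by an inner automorphism of $G$.
\end{itemize}
Such a group has exactly one conjugacy class of elements of each finite order. Our main result is that this can happen in a finitely generated group of subexponential growth.

\begin{thm}{\bf \ref{thm:main}}
There are $2^{\aleph_0}$ pairwise non-isomorphic $2$-generated groups of intermediate growth with Hall's property. Each of them is the union of the conjugates of a subgroup isomorphic to Hall's universal group.
\end{thm}

Groups of intermediate growth are amenable, so the next theorem answers our question.

\begin{thm}{\bf \ref{thm:simple}}
Suppose that $G$ has Hall's property. Then $G=g^G\cdot g^G$ for every $g\neq 1$, so $G$ is $2$-boundedly simple. Moreover, every nontrivial word map on $G$ is surjective. In particular $G$ is divisible, and each of its elements is a commutator.
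\end{thm}

The bound $2$ cannot be lowered for any infinite group of subexponential growth (Proposition \ref{prop:sharp}). The first nontrivial finitely generated divisible groups are due to Guba \cite{guba}, and finitely generated groups with surjective word maps are due to Mikhajlovskii and Ol'shanskii \cite{mo}. Osin \cite{osin} embedded every countable group in a $2$-generated group in which elements of equal order are conjugate. All of these results use small cancellation. To our knowledge, no infinite finitely generated amenable group was known to be boundedly simple, or to be divisible.

In the last section we turn to actions. The groups of \cite{jm,nek} come with measure preserving actions that are very far from free. Our groups have no such actions.

\begin{thm}{\bf \ref{thm:act}}
Suppose that $G$ is countable and has Hall's property. Then every character of $G$ is a convex combination of the trivial and the regular character. Every measure preserving action of $G$ on a standard probability space is essentially free outside the set of global fixed points.
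\end{thm}

We obtain $G$ as a direct limit of groups $W(X)$, where $X$ is a finite set and $W(X)$ is a semidirect product of a right-angled Artin group and $\Sym(X)$. There are two kinds of homomorphisms $W(X)\to W(Y)$, and both are surjective on commutator subgroups. This keeps the limit finitely generated. A map of the first kind (Proposition \ref{prop:free}) makes $\Sym(X)$ act freely on $Y$, so that no permutation keeps a small support. A map of the second kind (Proposition \ref{prop:slow}) is built from the action of Grigorchuk's group on the binary rooted tree. It makes one large ball small, and it turns prescribed elements into conjugates of permutations. We apply the two kinds alternately.

Several ingredients are borrowed. Iterating free actions of symmetric groups is Hall's construction of $U$. The groups $W(X)$ are akin to the braided diagram groups of \cite{gs}, and the generators in Lemma \ref{lem:derived} are modelled on those of Bestvina--Brady groups \cite{bb}. Intersecting conditions by means of commutators, as in Proposition \ref{prop:free}, is familiar from \cite{barr}. Hiding generators at distant points of a Schreier graph of Grigorchuk's group, and estimating growth by inverted orbits, are methods of Bartholdi and Erschler \cite{be,be2}; see also \cite{kp,nek}. What is new is a single family of groups on which both operations can be performed, indefinitely and without adding generators.

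Our groups are periodic and are given by infinitely many relations, so the following is not settled here.

\begin{qu}
Can an infinite finitely generated amenable boundedly simple group be torsion-free? Can it be finitely presented?
\end{qu}

\section{Notation and Preliminaries}

Groups act on the left, $[g,h]=ghg^{-1}h^{-1}$, and $g^G$ is the conjugacy class of $g$. For $Z\subseteq X$ we regard $\Sym(Z)$ as a subgroup of $\Sym(X)$. We use the following elementary fact about finite sets.
\begin{itemize}
\item[$(\spadesuit)$] If $|Z|,|Z'|\geq 3$ and $Z\cap Z'\neq\emptyset$, then $\Alt(Z)$ and $\Alt(Z')$ generate $\Alt(Z\cup Z')$.
\end{itemize}

For a finite subset $S$ of a group, the \emph{$S$-ball of radius $\ell$} is the set of products of at most $\ell$ elements of $S\cup S^{-1}$. Its cardinality $\gamma_S(\ell)$ is submultiplicative in $\ell$, so
\[\lim_{\ell\to\infty}\gamma_S(\ell)^{1/\ell}=\inf_{\ell\geq 1}\gamma_S(\ell)^{1/\ell}.\]
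The group $\langle S\rangle$ has \emph{subexponential growth} if this number is $1$, and in that case it is amenable. It has \emph{intermediate growth} if in addition $\gamma_S$ is not bounded by a polynomial. A group of polynomial growth is virtually nilpotent \cite{gromov}, so it cannot be both infinite and periodic.

\emph{Grigorchuk's group} $\Gr$ is the group of automorphisms of the binary rooted tree generated by the involutions $a,b,c,d$ which act on finite and infinite binary words by
\begin{align*}
a(0w)&=1w, & b(0w)&=0a(w), & c(0w)&=0a(w), & d(0w)&=0w,\\
a(1w)&=0w, & b(1w)&=1c(w), & c(1w)&=1d(w), & d(1w)&=1b(w).
\end{align*}
Since $d=bc$, it is generated by $a,b,c$, and we measure length in $\Gr$ with respect to these three elements. Let $V_m=\{0,1\}^m$ be the $m$-th level of the tree.

\begin{theorem} \label{thm:grig}
There is a constant $D\geq 1$ such that the following hold for all $m,r\geq 1$.
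\begin{enumerate}
\item {\rm\cite{grig}} The group $\Gr$ is periodic and acts transitively on $V_m$.
\item {\rm\cite{bar}} At most $\exp(Dr^{0.77})$ elements of $\Gr$ have length $\leq r$.
\item {\rm\cite{be}} For all $t_1,\ldots,t_r\in\{1,a,b,c\}$, the set
$\{t_1t_2\cdots t_i(1^\infty) : 0\leq i\leq r\}$ has at most $Dr^{0.77}$ elements.
\end{enumerate}
\end{theorem}

The exponent in \cite{bar,be} is $0.767\ldots$. The set in $(3)$ is called an \emph{inverted orbit} in \cite{be}, where actions are written on the right.

For $v\in V_m$, let $N_r(v)$ be the set of images of $v$ under elements of length at most $r$. For $m\geq 2$ we distinguish two vertices of $V_m$:
\[v_0=1^m,\qquad v_1=1^{m-1}0.\]

\begin{lemma} \label{lem:tree}
Let $r\geq 1$.
\begin{enumerate}
\item $|N_r(v)|\leq 2r+1$ for every $v\in V_m$.
\item $N_r(v_0)\cap N_r(v_1)=\emptyset$ for all sufficiently large $m$.
\item For $t_1,\ldots,t_r\in\{1,a,b,c\}$ and $\eps\in\{0,1\}$, the set $\{t_1\cdots t_i(v_\eps) : 0\leq i\leq r\}$ has at most $2Dr^{0.77}$ elements.
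\end{enumerate}
\end{lemma}
\begin{proof}
The generator $a$ changes the first letter of a word. Each of $b$, $c$ either fixes the word or changes just the letter following the first $0$. So in the Schreier graph each vertex has at most two neighbors other than itself, which gives $(1)$.

It also follows that $g(1^\infty)$ contains only finitely many zeros, for each $g\in\Gr$. If $m$ is large, then the $m$-th letter of $g(1^\infty)$ is $1$ for all $g$ of length at most $2r$. Hence $g(v_0)\neq v_1$ for these $g$, which gives $(2)$.

Finally, $g(v_\eps)$ and $g(1^\infty)$ have the same first $m-1$ letters, so $(3)$ follows from Theorem \ref{thm:grig}$(3)$.
\end{proof}

\section{The groups $W(X)$ and maps between them}

Fix the following sets, with $10$ and $22$ elements respectively:
\[I=\{1,2,3,4,5\}\times\{0,1\},\qquad C=(I\sqcup\{*\})\times\{1,2\}.\]
For $\eps\in\{0,1\}$ put $I_\eps=\{1,\ldots,5\}\times\{\eps\}$. Throughout, $X$ is a finite set with at least $8$ elements. A \emph{pair} in $X$ is an ordered pair of distinct points. Two pairs are \emph{disjoint} if they have no point in common.

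\begin{definition}
Let $\Lambda(X)$ be the group with generators $s(e)$, for $s\in I$ and $e$ a pair in $X$, and relations
\[[s(e),s'(f)]=1\quad\text{for $s,s'\in I$ and disjoint pairs $e,f$.}\]
Let $W(X)=\Lambda(X)\rtimes\Sym(X)$, where $\sigma s(e)\sigma^{-1}=s(\sigma e)$. Let $H(X)$ be the commutator subgroup of $W(X)$.
\end{definition}

An element of $W(X)$ is \emph{supported on} $Z\subseteq X$ if it lies in the subgroup generated by $\Sym(Z)$ and by the elements $s(e)$ with $e$ a pair in $Z$. Elements supported on disjoint sets commute.

\begin{lemma} \label{lem:derived}
The group $H(X)$ is perfect. It is generated by $\Alt(X)$ and the elements $s(e)s(f)^{-1}$, where $s\in I$ and $e,f$ are disjoint pairs.
\end{lemma}
\begin{proof}
Let $L$ be the subgroup generated by the $3$-cycles and the elements $s(e)s(f)^{-1}$. It is normalized by $\Sym(X)$. Let $u$ be one of these generators, so that $u$ is supported on a set $Z$ of at most $4$ points. Given $s\in I$ and a pair $e$, choose a pair $f$ disjoint from $e$ and from $Z$. Then $s(f)$ commutes with $u$ and with $s(e)$. So conjugating $u$ by $s(e)^{\pm1}$ is the same as conjugating it by $(s(e)s(f)^{-1})^{\pm1}\in L$. Hence $L$ is normal in $W(X)$.

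Modulo $L$ all transpositions are equal, and for each $s$ all the $s(e)$ are equal. Any two of these classes have representatives supported on disjoint sets. Thus $W(X)/L$ is abelian, and $H(X)\subseteq L$.

If $\sigma\in\Alt(X)$ sends $e$ to $f$, then $s(e)s(f)^{-1}=[s(e),\sigma]$. So $L$ is the normal closure of the perfect group $\Alt(X)$. Therefore $L$ is perfect and $L=H(X)$.
\end{proof}

Now let $B$ be a nonempty finite set and $Y=B\times C$. We identify $\pi\in\Sym(B)$ with the permutation $\pi\times\id_C$ of $Y$, which is even because $|C|$ is even. For $P\subseteq B$ define
\[\zeta_P=\prod_{\beta\in P}\ \prod_{s\in I}s\big((\beta,s,1),(\beta,s,2)\big)\in W(Y),\qquad \zeta=\zeta_B.\]
The pairs occurring here are mutually disjoint, so the factors commute. The element $\zeta_P$ is supported on $P\times C$, and $\zeta=\zeta_P\zeta_{B\setminus P}$. This gives two rules.
\begin{itemize}
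\item[(Z1)] If $\pi\in\Sym(B)$, then $\pi\zeta_P\pi^{-1}=\zeta_{\pi P}$. In particular $\pi$ commutes with $\zeta$.
\item[(Z2)] If $g$ is supported on $P\times C$, then $\zeta g\zeta^{-1}=\zeta_Pg\zeta_P^{-1}$, and this element is again supported on $P\times C$.
\end{itemize}

\begin{lemma} \label{lem:twist}
Let $\beta\in B$ and $g=\zeta_{\{\beta\}}g'$, where $g'$ is supported on $(B\setminus\{\beta\})\times C$; for example, $g=\zeta$. Then $\Alt(Y)$ and $g\Alt(Y)g^{-1}$ generate $H(Y)$.
\end{lemma}
\begin{proof}
Both groups lie in $H(Y)$. Given $s\in I$, put
\[e=((\beta,s,1),(\beta,s,2)),\qquad f=((\beta,*,1),(\beta,*,2)),\]
and let $\sigma$ be the product of two transpositions which exchanges $e$ and $f$. Then $g=s(e)g''$, where $g''$ is supported away from $e$ and $f$. Hence
\[g\sigma g^{-1}\sigma^{-1}=[s(e),\sigma]=s(e)s(f)^{-1}.\]
Since $\Alt(Y)$ is $4$-transitive, we obtain all the generators in Lemma \ref{lem:derived}.
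\end{proof}

\begin{definition}
A homomorphism $\varphi\colon W(X)\to W(Y)$ is \emph{admissible} if $|Y|>|X|$ and
\begin{itemize}
\item[(A1)] $\varphi$ restricts to an embedding of $\Sym(X)$ in $\Alt(Y)$,
\item[(A2)] $\varphi(H(X))=H(Y)$,
\item[(A3)] $\varphi(W(X))\subseteq H(Y)\Sym(Y)$.
\end{itemize}
\end{definition}

The next lemma reduces the construction of admissible maps to a problem about finite permutation groups.

\begin{lemma} \label{lem:maps}
Let $\Sym(X)$ act faithfully on a finite set $B$, and hence on $Y=B\times C$. Suppose that for each pair $e$ in $X$ we are given a set $B_e\subseteq B$ and permutations $\rho_s(e)\in\Sym(B_e\times C)$, $s\in I$, such that
\begin{enumerate}
\item $B_e\cap B_f=\emptyset$ whenever $e$ and $f$ are disjoint,
\item $\sigma\rho_s(e)\sigma^{-1}=\rho_s(\sigma e)$ for all $\sigma\in\Sym(X)$,
\item for each $\eps\in\{0,1\}$, the permutations $\rho_s(e)$, with $s\in I_\eps$ and $e$ arbitrary, generate a group containing $\Alt(Y)$.
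\end{enumerate}
Then the action $\Sym(X)\to\Sym(Y)$ extends to an admissible homomorphism $\varphi\colon W(X)\to W(Y)$ with
\[\varphi(s(e))=\zeta^{\eps}\rho_s(e)\zeta^{-\eps}\quad\text{for } s\in I_\eps.\]
\end{lemma}
\begin{proof}
By (Z2), $\varphi(s(e))$ is supported on $B_e\times C$, so $(1)$ gives the relations of $\Lambda(X)$. By (Z1), the image of $\Sym(X)$ commutes with $\zeta$, so $(2)$ gives the relations of the semidirect product. Thus $\varphi$ is well defined.

The action on $B$ is faithful, so $|B|\geq|X|$ and (A1) holds. Each generator of $W(X)$ is sent to a conjugate of a permutation, which gives (A3). By $(3)$, the image of $\varphi$ contains $\Alt(Y)$ and $\zeta\Alt(Y)\zeta^{-1}$, so it contains $H(Y)$ by Lemma \ref{lem:twist}. As $H(Y)$ is perfect, passing to commutator subgroups gives $\varphi(H(X))\supseteq H(Y)$. The opposite inclusion holds for every homomorphism.
\end{proof}

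Our first application makes $\Sym(X)$ act freely. We produce two maps in order to get uncountably many groups later.

\begin{proposition} \label{prop:free}
There are a finite set $Y$ and admissible homomorphisms $\varphi,\varphi'\colon W(X)\to W(Y)$, through each of which $\Sym(X)$ acts freely on $Y$. Moreover, there is $h\in H(X)$ with $\varphi(h)=1$ and $\varphi'(h)\in\Sym(Y)\setminus\{1\}$.
\end{proposition}
\begin{proof}
Let $B=\Sym(X)\times X$, with the free action $\sigma(\pi,i)=(\sigma\pi,i)$. Then
\[Y=\Sym(X)\times\Phi,\quad\text{where }\Phi=X\times C.\]
For $A\subseteq\Sym(X)$ and $g\in\Sym(\Phi)$, let $g_A$ be the permutation of $Y$ which sends $(\pi,u)$ to $(\pi,gu)$ if $\pi\in A$, and fixes it otherwise. For $i,y\in X$ put $A(i,y)=\{\pi : \pi(i)=y\}$, so that $\sigma A(i,y)=A(i,\sigma y)$.

Fix points $o\in X$ and $u_0\in\Phi$, two generators $p,q$ of $\Sym(\Phi)$, and for each $i\in X$ a transposition $\tau_i\in\Sym(\{i\}\times C)$. For a pair $e=(x,y)$ let
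\[B_e=\big(A(o,x)\cup A(o,y)\big)\times X,\]
and define
\[\rho_1(e)=p_{A(o,x)},\qquad \rho_2(e)=q_{A(o,x)},\qquad
\rho_3(e)=\prod_{i\neq o}(\tau_i)_{A(o,x)\cap A(i,y)}.\]
Let $\rho_4(e)$ exchange $(\pi,u_0)$ with $((x\ y)\pi,u_0)$ for every $\pi\in A(o,x)$, and fix all other points. To define $\varphi$ take $\rho_5(e)=1$, and to define $\varphi'$ take $\rho_5(e)=\rho_4(e)$. In both cases put $\rho_{(j,\eps)}(e)=\rho_j(e)$.

These permutations are supported on $B_e\times C$. Condition $(1)$ of Lemma \ref{lem:maps} holds because $\pi(o)$ cannot lie in two disjoint pairs. Condition $(2)$ follows from $\sigma A(i,y)=A(i,\sigma y)$ and $\sigma(x\ y)\pi=(\sigma x\ \sigma y)\sigma\pi$. It remains to show that the group $L$ generated by all $\rho_j(e)$ with $j\leq4$ contains $\Alt(Y)$.

\begin{claim}
$L$ contains $\Alt(\{\pi\}\times\Phi)$ for every $\pi\in\Sym(X)$.
\end{claim}
\begin{proof}[Proof of the claim]
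Call $A\subseteq\Sym(X)$ \emph{good} if $g_A\in L$ for all $g\in\Alt(\Phi)$. Since $[g_A,g'_{A'}]=[g,g']_{A\cap A'}$ and $\Alt(\Phi)$ is perfect, the intersection of two good sets is good.

Let $i\neq o$, $x\neq y$ and $A=A(o,x)\cap A(i,y)$. Using $\rho_1$ and $\rho_2$ we see that $g_{A(o,x)}\in L$ for all $g\in\Sym(\Phi)$. Conjugation by these elements shows that $\{g\in\Sym(\Phi) : g_A\in L\}$ is a normal subgroup of $\Sym(\Phi)$. Choose $g\in\Sym(\{i\}\times C)$ which does not commute with $\tau_i$. It commutes with $\tau_j$ for $j\neq i$, so
\[\left[g_{A(o,x)},\rho_3(x,y)\right]=[g,\tau_i]_A.\]
Hence this normal subgroup is nontrivial, and $A$ is good. Finally,
\[\{\pi\}=\bigcap_{i\neq o}\big(A(o,\pi(o))\cap A(i,\pi(i))\big)\]
is good.
\end{proof}

Let $i\neq o$ and $\pi'=\pi\circ(o\ i)=(\pi(o)\ \pi(i))\circ\pi$. Conjugating $\Alt(\{\pi\}\times\Phi)$ by $\rho_4(\pi(o),\pi(i))$ gives the alternating group of the set
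\[\big(\{\pi\}\times(\Phi\setminus\{u_0\})\big)\cup\{(\pi',u_0)\},\]
which meets both $\{\pi\}\times\Phi$ and $\{\pi'\}\times\Phi$. The transpositions $(o\ i)$ generate $\Sym(X)$, so $(\spadesuit)$ yields $\Alt(Y)\subseteq L$. Thus Lemma \ref{lem:maps} applies.

For the last assertion take $h=s(e)s(f)^{-1}$, with $s=(5,0)$ and $e,f$ disjoint.
\end{proof}

The second application controls growth and torsion.

\begin{proposition} \label{prop:slow}
Let $S\subseteq W(X)$ be finite, let $k\in\N$, and let $\mathcal F$ be a finite family of subgroups of $W(X)$, each of which is finite or cyclic. Then there is an admissible homomorphism $\varphi\colon W(X)\to W(Y)$ such that
\begin{enumerate}
\item $\gamma_{\varphi(S)}(\ell)\leq\exp(\ell^{0.8})$ for some $\ell>k$,
\item for each $F\in\mathcal F$, the group $\varphi(F)$ is conjugate in $W(Y)$ to a subgroup of $\Sym(Y)$.
\end{enumerate}
\end{proposition}
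\begin{proof}
We define a map $\varphi_m$ for each $m\geq2$, and show that it has both properties when $m$ is large.

Let $B=X\times V_m$ and $Y=B\times C$. The group
\[Q=\Gr^X\rtimes\Sym(X)\]
is periodic and does not depend on $m$. It acts on $B$, the element $(g_x)_{x\in X}\,\sigma$ sending $(x,v)$ to $(\sigma x,g_{\sigma x}v)$. So it acts on $Y$, by permutations which commute with $\zeta$. In formulas in $W(Y)$, an element of $Q$ stands for the corresponding permutation. Write $a_x,b_x,c_x$ for the generators of the $x$-th factor of $\Gr^X$.

For $e=(x,y)$ put $B_e=\{x,y\}\times V_m$, and for $\eps\in\{0,1\}$ put
\[\rho_{(1,\eps)}(e)=a_x,\qquad \rho_{(2,\eps)}(e)=b_x,\qquad \rho_{(3,\eps)}(e)=c_x.\]
Fix two generators of $\Sym(\{1,2\}\times C)$. Let $\rho_{(4,\eps)}(e)$ and $\rho_{(5,\eps)}(e)$ be the permutations of $\{x,y\}\times\{v_\eps\}\times C$ obtained from them by the bijection
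\[(1,z)\mapsto(x,v_\eps,z),\qquad (2,z)\mapsto(y,v_\eps,z).\]

Conditions $(1)$ and $(2)$ of Lemma \ref{lem:maps} are immediate. For fixed $\eps$, the group in condition $(3)$ contains the image of $\Gr^X$ and all the groups $\Sym(\{x,y\}\times\{v_\eps\}\times C)$. As $\Gr$ is transitive on $V_m$, it contains every transposition of two points of $Y$ with different $X$-coordinates. So it equals $\Sym(Y)$. Let $\varphi_m$ be the resulting admissible homomorphism.

There is also a homomorphism $\theta\colon W(X)\to Q$, independent of $m$, which is the identity on $\Sym(X)$ and sends $s(x,y)$, for $s=(j,\eps)$ and $j=1,\ldots,5$, to $a_x,b_x,c_x,1,1$ respectively. Let $\Sigma$ be the finite generating set of $W(X)$ consisting of $\Sym(X)$ and all $s(e)^{\pm1}$.

\begin{claim}
Let $r\geq 1$, and let $m$ be such that $N_r(v_0)\cap N_r(v_1)=\emptyset$. If $w$ lies in the $\Sigma$-ball of radius $r$, then
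\[\varphi_m(w)=f_0\cdot\zeta f_1\zeta^{-1}\cdot\theta(w), \tag{$\bigstar$}\]
where $f_\eps\in\Sym(X\times N_r(v_\eps)\times C)$ moves at most $K=44|X|Dr^{0.77}$ points.
\end{claim}
\begin{proof}[Proof of the claim]
Write $w=t_1\cdots t_r$ with $t_i\in\Sigma$, and let $g_i=\theta(t_1\cdots t_i)$. Say that $i$ has \emph{type} $\eps$ if $t_i=s(e)^{\pm1}$ with $s\in\{(4,\eps),(5,\eps)\}$. In that case $\theta(t_i)=1$ and $\varphi_m(t_i)=\zeta^\eps h_i\zeta^{-\eps}$, for some $h_i\in\Sym(X\times\{v_\eps\}\times C)$. If $i$ has no type, then $\varphi_m(t_i)=\theta(t_i)$ by (Z1). Moving the letters without type to the right, we find that $\varphi_m(w)\theta(w)^{-1}$ is the product, in increasing order of $i$, of the elements
\[\zeta^\eps\left(g_ih_ig_i^{-1}\right)\zeta^{-\eps},\qquad\text{$i$ of type $\eps\in\{0,1\}$.}\]

Write $g_i=(g_{i,x})_{x\in X}\,\sigma_i$. For each $x$ we have $g_{0,x}=1$ and $g_{i,x}\in g_{i-1,x}\{1,a,b,c\}$. If $i$ has type $\eps$, then the permutation $g_ih_ig_i^{-1}$ is supported on $O_\eps\times C$, where
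\[O_\eps=\{(x,g_{j,x}v_\eps) : x\in X,\ 0\leq j\leq r\}\subseteq X\times N_r(v_\eps).\]
By Lemma \ref{lem:tree}$(3)$, $|O_\eps\times C|\leq K$. The sets $O_0$ and $O_1$ are disjoint, so by (Z2) the factors of type $0$ commute with the factors of type $1$. Collecting the factors of each type gives $(\bigstar)$.
\end{proof}

We prove $(1)$. By Theorem \ref{thm:grig}$(2)$, there are at most $|X|!\exp(|X|Dr^{0.77})$ possibilities for $\theta(w)$ in $(\bigstar)$. By Lemma \ref{lem:tree}$(1)$, $f_\eps$ permutes a set which does not depend on $w$ and has at most $M=22|X|(2r+1)$ elements. It is determined by a list of at most $K$ points and their images, so there are at most $M^{2K}$ possibilities for it. Therefore
\[\log\gamma_{\varphi_m(\Sigma)}(r)\leq \log\left(|X|!\right)+|X|Dr^{0.77}+4K\log M\leq D'r^{0.78},\]
where $D'$ depends only on $|X|$. By Lemma \ref{lem:tree}$(2)$, for each $r$ this holds for all sufficiently large $m$. Let $S$ lie in the $\Sigma$-ball of radius $n\geq1$. Choose $\ell>k$ with $D'(n\ell)^{0.78}\leq\ell^{0.8}$, and take $r=n\ell$. Then $(1)$ holds for all sufficiently large $m$.

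We prove $(2)$. Let $F\in\mathcal F$. Since $Q$ is periodic, $\theta(F)$ is finite. Choose $r\geq1$ such that $F$ is generated by elements of the $\Sigma$-ball of radius $r$, and such that all $\Gr$-coordinates of all elements of $\theta(F)$ have length at most $r$. The sets
\[P_\eps=\theta(F)\cdot\big(X\times N_r(v_\eps)\big)\subseteq X\times N_{2r}(v_\eps),\qquad \eps\in\{0,1\},\]
are $\theta(F)$-invariant, and they are disjoint for all sufficiently large $m$. For such $m$, apply $(\bigstar)$ to one of the chosen generators $w$ of $F$. The element $\zeta_{P_1}$ commutes with $\theta(w)$ by (Z1), and with $f_0$ because $P_0\cap P_1=\emptyset$. Also $\zeta f_1\zeta^{-1}=\zeta_{P_1}f_1\zeta_{P_1}^{-1}$ by (Z2). Hence
\[\zeta_{P_1}^{-1}\,\varphi_m(w)\,\zeta_{P_1}=f_0f_1\theta(w)\in\Sym(Y).\]
The conjugating element is the same for all the generators, so it conjugates $\varphi_m(F)$ into $\Sym(Y)$. As $\mathcal F$ is finite, one value of $m$ serves for $(1)$ and for all $F\in\mathcal F$.
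\end{proof}

\section{Bounded simplicity of the limit groups}

\begin{theorem} \label{thm:main}
There are $2^{\aleph_0}$ pairwise non-isomorphic $2$-generated groups of intermediate growth with Hall's property. Each of them is the union of the conjugates of a subgroup isomorphic to Hall's universal group.
\end{theorem}
\begin{proof}
Let $X_0=\{1,2,3\}\times C$.

\begin{claim}
There is a two-element set $S_0\subseteq W(X_0)$ with $H(X_0)\subseteq\langle S_0\rangle$.
\end{claim}
\begin{proof}[Proof of the claim]
Let $\sigma=(1\ 2)\times\id_C$ and $t=\zeta_{\{1\}}\sigma\zeta_{\{1\}}^{-1}$. Then $t$ is an involution supported on $\{1,2\}\times C$. Let $\tau$ be a $3$-cycle in $\{3\}\times C$, and let $\kappa$ be a cyclic permutation of $X_0$ in which the three points moved by $\tau$ are consecutive. Put $S_0=\{t\tau,\kappa\}$. The elements $t$ and $\tau$ commute and have coprime orders, so both lie in $\langle S_0\rangle$. By $(\spadesuit)$, $\langle S_0\rangle$ contains $\Alt(X_0)$. Hence it contains $t\sigma=\zeta_{\{1\}}\zeta_{\{2\}}^{-1}$, and Lemma \ref{lem:twist} applies.
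\end{proof}

We define admissible homomorphisms $\varphi_k\colon W(X_k)\to W(X_{k+1})$ by induction on $k\geq0$, and put $S_{k+1}=\varphi_k(S_k)$.
\begin{itemize}
\item For even $k$, apply Proposition \ref{prop:slow} to $S_k$, to $k$, and to the family of all finite or cyclic subgroups which are generated by a subset of the $S_k$-ball of radius $k$.
\item For odd $k$, take either of the two maps of Proposition \ref{prop:free}.
\end{itemize}
Let $G$ be the direct limit, and let $S$ be the image of $S_0$ in $G$.

\emph{Generation.} By the claim and (A2), $H(X_k)\subseteq\langle S_k\rangle$ for every $k$. By (A3), (A2) and (A1),
\[\varphi_{k+1}\varphi_k(W(X_k))\subseteq\varphi_{k+1}\big(H(X_{k+1})\Sym(X_{k+1})\big)\subseteq H(X_{k+2}).\]
Hence $G=\langle S\rangle$.

\emph{Hall's property.} By (A1), each $\Sym(X_k)$ embeds in $G$, and these subgroups form an increasing chain. Let $U$ be their union. Since $|X_k|\to\infty$, every finite group embeds in $U$. This gives (H2).

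Every cyclic or finite subgroup $F$ of $G$ is conjugate to a subgroup of some $\Sym(X_k)$. Indeed, if $F$ is cyclic, represent a generator by a word in $S$. If $F$ is finite, represent each of its elements by a word in $S$; these words satisfy the multiplication table of $F$ in $W(X_k)$ for all large $k$. In both cases, for large even $k$ the words generate a member of the family used at step $k$, and this member maps onto $F$. Now use Proposition \ref{prop:slow}$(2)$. In particular (H1) holds, and $G$ is the union of the conjugates of $U$.

Consider two embeddings of a finite group $F$ in $U$. Their images lie in $\Sym(X_k)$ for some odd $k$. By Proposition \ref{prop:free}, they define two free actions of $F$ on the finite set $X_{k+1}$. Such actions are isomorphic, so the embeddings are conjugate in $\Sym(X_{k+1})$. Thus $U$ is Hall's universal group. Together with the previous paragraph, this proves (H3).

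\emph{Growth.} The $S$-ball of radius $\ell$ is the image of the $S_{k+1}$-ball of radius $\ell$. By Proposition \ref{prop:slow}$(1)$, $\gamma_S(\ell)\leq\exp(\ell^{0.8})$ for infinitely many $\ell$. So $\inf_\ell\gamma_S(\ell)^{1/\ell}=1$, and $G$ has subexponential growth. As $G$ is infinite and periodic, its growth is intermediate.

\emph{The number of groups.} Make the choice at each even step a fixed function of the preceding steps. There remain $2^{\aleph_0}$ sequences of choices at the odd steps. Suppose that two sequences first differ at step $k$, and write the element $h\in H(X_k)$ of Proposition \ref{prop:free} as a word in the two generators. This word is trivial in one limit. In the other it is a nontrivial element of $\Sym(X_{k+1})$. So the limits are quotients of the free group of rank $2$ by $2^{\aleph_0}$ distinct normal subgroups. A countable group has only countably many generating pairs, so there are $2^{\aleph_0}$ isomorphism types among them.
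\end{proof}

Hall's property lets us solve equations in $G$ by solving them in finite groups. We use Miller's theorem \cite{miller}: for all integers $l,m,n\geq2$, some finite group contains elements $x$, $y$ of orders $l$, $m$ such that $xy$ has order $n$. (This also follows from the residual finiteness of triangle groups.)

\begin{theorem} \label{thm:simple}
Suppose that $G$ has Hall's property. Then $G=g^G\cdot g^G$ for every $g\neq 1$, so $G$ is $2$-boundedly simple. Moreover, every nontrivial word map on $G$ is surjective. In particular $G$ is divisible, and each of its elements is a commutator.
\end{theorem}
\begin{proof}
By (H1) and (H3), elements of $G$ of the same order are conjugate. Let $g\neq1$. Then $g^{-1}\in g^G$, so $1\in g^G\cdot g^G$. Let $h\neq1$. By Miller's theorem and (H2), there are $x,y\in G$ of the same order as $g$ such that $xy$ has the same order as $h$. Then $x,y\in g^G$ and $h$ is conjugate to $xy$, so $h\in g^G\cdot g^G$.

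Let $w$ be a nontrivial element of a free group. The set of values of $w$ in $G$ is invariant under conjugation. So it suffices to find, for each $n$, a finite group in which some value of $w$ has order $n$. By taking direct products we may assume that $n$ is a power of a prime $p$. Free groups are residually finite $p$-groups and $w^n\neq1$, so $w$ has order greater than $n$ in some finite $p$-quotient. Factor out central subgroups of order $p$, one at a time, until the group is trivial. At each step the order of $w$ is unchanged or is divided by $p$. Hence at some step it equals $n$.
\end{proof}

\begin{corollary}
There is an infinite $2$-generated amenable group $G$ such that every group elementarily equivalent to $G$, and in particular every ultrapower of $G$, is simple.
\end{corollary}
\begin{proof}
Take $G$ from Theorem \ref{thm:main}. The conclusion that $G=g^G\cdot g^G$ for all $g\neq1$ is a first order sentence.
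\end{proof}

\begin{proposition} \label{prop:sharp}
A finitely generated $1$-boundedly simple group of subexponential growth is finite.
\end{proposition}
\begin{proof}
Let $G$ be such a group and $1\neq g\in G$. Every nontrivial element is conjugate to $g$ or to $g^{-1}$. Suppose that $g$ has infinite order. Then $tgt^{-1}=g^{\pm2}$ for some $t$, so $t^2gt^{-2}=g^4$. Expanding $j$ in base $4$, we see that the distinct elements $g^j$, $0\leq j<4^n$, have length $O(n)$. This contradicts subexponential growth.

So all nontrivial elements have the same finite order, which must be a prime $p$. The automorphism group of $\langle g\rangle$ has order $p-1$, so the normalizer of $\langle g\rangle$ centralizes $g$. Hence $g,g^2,\ldots,g^{p-1}$ are pairwise non-conjugate, and $p\leq3$. Finitely generated groups of exponent $2$ or $3$ are finite.
\end{proof}

\section{Actions of the limit groups}

A \emph{character} of a group $G$ is a positive definite, conjugation invariant function $\tau\colon G\to\mathbb C$ with $\tau(1)=1$. The \emph{trivial} character is the constant $1$, and the \emph{regular} character is the indicator function of $\{1\}$. The passage from characters to free actions in the next theorem is known (see \cite{dm}); we include the short argument.

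\begin{theorem} \label{thm:act}
Suppose that $G$ is countable and has Hall's property. Then every character of $G$ is a convex combination of the trivial and the regular character. Every measure preserving action of $G$ on a standard probability space is essentially free outside the set of global fixed points.
\end{theorem}
\begin{proof}
Let $\tau$ be a character, and let $g,h\neq1$ have orders $m,n$. By Dirichlet's theorem there are arbitrarily large primes $q\equiv1\pmod{2mn}$. The group $F=\PSL_2(q)$ has a cyclic subgroup of order $(q-1)/2$. So after embedding $F$ in $G$, we find conjugates of $g$ and $h$ in $F$.

Every nontrivial irreducible character $\chi$ of $F$ has degree at least $(q-1)/2$. The centralizer in $F$ of an element $x\neq1$ has order at most $q+1$, so $|\chi(x)|\leq\sqrt{q+1}$ by the orthogonality relations. The restriction of $\tau$ to $F$ is a convex combination of the normalized irreducible characters $\chi/\chi(1)$. If $\lambda_q\in[0,1]$ is the coefficient of the trivial one, then
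\[|\tau(g)-\lambda_q|,\ |\tau(h)-\lambda_q|\ \leq\ \frac{2\sqrt{q+1}}{q-1}.\]
Letting $q\to\infty$, we see that $\tau$ takes a constant value $\lambda\in[0,1]$ on $G\setminus\{1\}$. This is the first assertion.

Now let $G$ act on $(\Omega,\mu)$. After removing the global fixed points and normalizing the measure, we may assume that there are none. As $G$ is infinite and simple, all orbits are then infinite. Give $R=\{(x,y) : y\in Gx\}$ the measure obtained by integrating the counting measures on the sets $\{x\}\times Gx$ against $\mu$. The group $G$ acts unitarily on $L^2(R)$ through the second coordinate. If $\xi$ is the indicator function of the diagonal, then
\[\tau(g)=\langle g\xi,\xi\rangle=\mu\{x : gx=x\}\]
is a character. Let $\lambda$ be its value on $G\setminus\{1\}$.

Take distinct elements $g_1,g_2,\ldots$ of $G$ and a weak limit point $\eta$ of the vectors $g_i\xi$. Then $\eta$ lies in the closed span of $G\xi$, and $\langle\eta,h\xi\rangle=\lambda$ for every $h\in G$. These conditions determine $\eta$, so $\eta$ is $G$-invariant. Thus $\eta$ is constant on almost every set $\{x\}\times Gx$. These sets are infinite, so $\eta=0$ and $\lambda=0$.
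\end{proof}

\begin{corollary}
Let $G$ be one of the groups of Theorem \ref{thm:main}. Then every action of $G$ by homeomorphisms of a nonempty compact metrizable space has a global fixed point or a point with trivial stabilizer.
\end{corollary}
\begin{proof}
Since $G$ is amenable, there is an invariant Borel probability measure. Apply Theorem \ref{thm:act} to it.
\end{proof}

\end{document}
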